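\documentclass[a4paper]{amsart}
\usepackage{amsthm,mathtools,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}

\title[Rational maps onto O'Grady tenfolds]{O'Grady tenfolds as rational images of hyperk\"ahler manifolds of $K3^{[5]}$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a hyperk\"ahler manifold of $K3^{[5]}$-type with a polarization of square $24$ and divisibility $4$. We prove that $X$ admits a dominant rational map of degree $2^{10}$ to a hyperk\"ahler manifold of O'Grady's ten-dimensional type. These manifolds $X$ form a locally complete family. Its very general member has Picard number one, so it has no Lagrangian fibration and is not a moduli space of sheaves on a K3 surface. The O'Grady tenfolds so obtained depend on $20$ moduli, which is the largest possible number.
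\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a complex projective \emph{hyperk\"ahler manifold}, that is, a simply connected projective manifold whose holomorphic two-forms are spanned by a symplectic form. Let $q$ be the Beauville--Bogomolov--Fujiki form on $\mathrm{H}^2(X,\mathbb{Z})$. The \emph{divisibility} of a primitive class $L$ is the positive generator of the ideal $q(L,\mathrm{H}^2(X,\mathbb{Z}))$. Two of the known deformation types in dimension ten come from sheaves on K3 surfaces: the type $K3^{[5]}$, with $b_2=23$, and the type $OG10$ found by O'Grady~\cite{OG}, with $b_2=24$.

Rational maps between different deformation types are scarce, and they have been useful when they exist. Mongardi, Rapagnetta and Sacc\`a~\cite{MRS} computed the Hodge numbers of O'Grady's sixfolds by exhibiting special ones as birational quotients of manifolds of $K3^{[3]}$-type. Floccari~\cite{Fl} showed that every sixfold of generalized Kummer type has a quotient birational to a manifold of $K3^{[3]}$-type; see also~\cite{FF}.

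For $OG10$, the maps that I know of come from Lagrangian fibrations. On a K3 surface $(S,h)$ of degree two, the compactified Jacobians of the linear system $|2h|$ are of $K3^{[5]}$-type in odd degree, and are birational to manifolds of type $OG10$ in even degree. These are the fibrations compared in~\cite{dCRS}. Squaring line bundles maps the first kind onto the second, over a $19$-dimensional family.

This leaves the question whether O'Grady tenfolds can be reached from a \emph{locally complete} family of polarized manifolds of $K3^{[5]}$-type. The very general member of such a family has neither a fibration nor an associated K3 surface. Our main result answers the question.

\begin{theorem}[=Theorem~\ref{thm:main}]\label{intro:main}
Let $X$ be a hyperk\"ahler manifold of $K3^{[5]}$-type with a primitive ample class of square $24$ and divisibility $4$. Then there is a dominant rational map of degree $2^{10}$ from $X$ to a projective hyperk\"ahler manifold of type $OG10$.
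\end{theorem}

The closest analogue is Voisin's self-map of degree $2^4$ of the variety of lines on a cubic fourfold~\cite{Vo}, which is defined through the projective geometry of the cubic. We use no projective model. We construct the map along infinitely many divisors of the moduli space, and bound it uniformly.

\begin{proposition}[=Proposition~\ref{prop:main} and Lemma~\ref{lem:ample}]\label{intro:prop}
Let $a\geq 8$ be even, and let $S$ be a K3 surface with $\operatorname{Pic}(S)=\mathbb{Z}h$ and $h^2=2a^2+6$. There is a dominant rational map of degree $2^{10}$ between moduli spaces of sheaves
\[
f\colon M(a+1,-h,a-1)\dashrightarrow M(2,0,-2).
\]
There are ample classes $L$ and $H$ on these spaces, of squares $24$ and $6$, such that $8L-f^*H$ is effective.
\end{proposition}

The constant $8$ does not depend on $a$. This allows the maps to be spread over the whole moduli space. The argument is explicit only for the moduli spaces in Proposition~\ref{intro:prop}; for other $X$ it proves existence without giving a formula.

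The map $f$ sends a bundle $B$ to the cokernel of a homomorphism $A\to B$, where $A$ is the syzygy bundle of $B^\vee$. The passage from $B$ to $A$ is the reflection of Mukai, Markman and Yoshioka; see~\cite{Ma,Yo}. Riemann--Roch for the pair $(A,B)$ does not force such a homomorphism to exist. However, $\Hom(A,B)=\mathrm{H}^1(B\otimes B)$, and Riemann--Roch for the summand $\Sym^2B$ does force it. This is explained in Section~\ref{sec:sym}, and Theorem~\ref{intro:main} is proved in Section~\ref{sec:proof}.

In Section~\ref{sec:moduli} we show that the number of moduli cannot be improved.

\begin{corollary}[=Corollary~\ref{cor:moduli}]
The manifolds of type $OG10$ in Theorem~\ref{intro:main} depend on $20$ moduli. A very general member of a locally complete, hence $21$-dimensional, polarized family of type $OG10$ is not dominated by any projective manifold of $K3^{[5]}$-type.
\end{corollary}

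\section{Symmetric squares of stable bundles on a K3 surface}\label{sec:sym}

Fix an even integer $a\geq 8$ and put $d=a^2+3$. Let $S$ be a complex K3 surface with $\operatorname{Pic}(S)=\mathbb{Z}h$, where $h$ is ample and $h^2=2d$. We abbreviate the Mukai vector $(r,ch,s)$ to $(r,c,s)$. The Mukai pairing is
\[
\langle(r,c,s),(r',c',s')\rangle=2dcc'-rs'-r's,
\]
and $\chi(x,y)=-\langle x,y\rangle$. The Mukai vector of a stable object has square at least $-2$. Set
\[
o=(1,0,1),\qquad \lambda=(1,0,-1),\qquad u=(a,-1,a),\qquad w=u+\lambda .
\]
Then $o=v(\cO_S)$, and
\begin{equation}\label{eq:lattice}
\lambda^2=2,\qquad u^2=6,\qquad \langle u,\lambda\rangle=0,\qquad w^2=8,\qquad u^\vee=2a\,o-u.
\end{equation}

Let $X=M(w)$ and $Y=M(2\lambda)$ be the moduli spaces of Gieseker semistable sheaves. For a flat family $\cK$ on $S\times T$, with projection $p$ to $T$, and a class $x$ on $S$, put
\[
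\theta_{\cK}(x)=c_1\bigl(Rp_*(x^\vee\otimes\cK)\bigr).
\]
We use the following facts; see~\cite{HL} for determinant line bundles.
\begin{enumerate}
\item $X$ is a projective hyperk\"ahler manifold of $K3^{[5]}$-type. It has a universal sheaf $\cB$, because $a+1$ and $a-1$ are coprime. Write $\theta=\theta_{\cB}$. On $w^\perp$, the map $\theta$ is given by the Mukai homomorphism, a Hodge isometry from $w^\perp\subset\mathrm{H}^*(S,\mathbb{Z})$ onto $\mathrm{H}^2(X,\mathbb{Z})$~\cite{Yo}.
\item $Y$ is a normal projective variety of dimension $10$. The blow-up $\widetilde Y$ of its reduced singular locus is a crepant resolution of type $OG10$~\cite{OG,LS}. The Mukai homomorphism embeds $\lambda^\perp$ isometrically in $\mathrm{H}^2(\widetilde Y,\mathbb{Z})$~\cite{PR}.
\item On both $X$ and $\widetilde Y$ one has $\int\alpha^{10}=945\,q(\alpha)^5$~\cite{Ra}.
\end{enumerate}

Let $L=\theta(3\lambda-u)$. Then $q(L)=24$. Since $(3\lambda-u)+w=4\lambda$, and since $\lambda$ and $w$ span a primitive sublattice, $L$ is primitive of divisibility $4$. Let $H$ be the line bundle on $Y$ whose pullback to the base of any family $\cF$ has class $-\theta_{\cF}(u)$. Then $q(H)=6$. Our goal is the following statement.

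\begin{proposition}\label{prop:main}
There is a dominant rational map $f\colon X\dashrightarrow Y$ of degree $2^{10}$ such that $8L-f^*H$ is effective.
\end{proposition}

We call $c$ the degree of a sheaf with first Chern class $ch$. We repeatedly use an elementary criterion:
\begin{quote}
$(*)$ A torsion-free sheaf of degree $-1$ is slope semistable if and only if it is slope stable, if and only if all its nonzero subsheaves have negative degree.
\end{quote}

\begin{lemma}\label{lem:syzygy}
Every $B\in X$ is locally free, with $h^0(B)=h^1(B)=0$ and $h^2(B)=2a$. Put $V=\mathrm{H}^2(B)=\mathrm{H}^0(B^\vee)^\vee$. Evaluation of sections gives an exact sequence
\begin{equation}\label{eq:syzygy}
0\to A\to V^\vee\otimes\cO_S\to B^\vee\to 0,
\end{equation}
where $A$ is a slope stable bundle with $v(A)=u-\lambda=(a-1,-1,a+1)$.
\end{lemma}

\begin{proof}
If $B^{\vee\vee}/B$ has length $t$, then $v(B^{\vee\vee})^2=8-2t(a+1)\geq-2$. Hence $t=0$. Stability gives $h^0(B)=0$.

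Suppose that $0\to B\to B'\to\cO_S\to0$ does not split. By $(*)$, a nonzero subsheaf of $B'$ of nonnegative degree would map isomorphically onto the ideal of a finite subscheme. It would split the sequence outside a finite set, hence everywhere, as $B'$ is locally free. So $B'$ is stable. But $v(B')^2=6-4a<-2$. Thus $h^1(B)=0$ and $h^2(B)=\chi(B)=2a$.

Let $A$ and $I$ be the kernel and image of the evaluation map. A globally generated torsion-free sheaf of degree zero is trivial. As $h^0(I)=2a$ exceeds the rank of $I$, the degree of $I$ is positive. By stability of $B^\vee$, the quotient $B^\vee/I$ then has finite length $t$.

The sheaf $A$ is locally free of degree $-1$. A saturated subsheaf of $A$ of nonnegative degree would be a trivial subbundle of $V^\vee\otimes\cO_S$. Since $h^0(A)=0$, criterion $(*)$ shows that $A$ is stable. Finally $v(A)=(a-1,-1,a+1+t)$ has square $8-2t(a-1)$, so $t=0$.
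\end{proof}

\begin{lemma}\label{lem:exist}
For every $B\in X$ we have $\Hom(A,B)=\mathrm{H}^1(B\otimes B)$. The natural map $\mathrm{H}^2(\Sym^2B)\to\Sym^2V$ is surjective, and its kernel has dimension $h^1(\Sym^2B)-1$. In particular, $\Hom(A,B)\neq0$.
\end{lemma}

\begin{proof}
Dualize~\eqref{eq:syzygy} and tensor with $B$. Since $h^0(B)=h^1(B)=0$, we get $\mathrm{H}^0(B\otimes B)=0$ and $\Hom(A,B)=\mathrm{H}^1(B\otimes B)$.

By~\eqref{eq:syzygy}, the kernel of the multiplication map
\[
\mathrm{H}^0(B^\vee)\otimes\mathrm{H}^0(B^\vee)\to\mathrm{H}^0(B^\vee\otimes B^\vee)
\]
is $\Hom(B,A)$. This group vanishes, since $B$ and $A$ are stable and $B$ has the larger slope. Taking symmetric parts and Serre duals gives the surjectivity.

We have $\ch(B)=(a+1,-h,-2)$. Let $\psi^2$ be the second Adams operation, so that $[\Sym^2B]-[\wedge^2B]=\psi^2[B]$. Riemann--Roch gives
\[
\chi(B\otimes B)=4a^2+4,\qquad \chi(\psi^2[B])=2a-6 .
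\]
Therefore $\chi(\Sym^2B)=2a^2+a-1=\dim\Sym^2V-1$, which gives the dimension of the kernel.
\end{proof}

\begin{lemma}\label{lem:coker}
Every nonzero homomorphism $\varphi\colon A\to B$ is injective. Its cokernel $F$ is Gieseker semistable, with $v(F)=2\lambda$ and
\begin{equation}\label{eq:double}
\ch_2(F)=2\ch_2(B)\quad\text{in }\mathrm{CH}_0(S)_{\mathbb{Q}}.
\end{equation}
\end{lemma}

\begin{proof}
If the kernel and the image were both nonzero, both would have negative degree by $(*)$. This is impossible, as their degrees add up to $-1$. So $\varphi$ is injective.

The saturation of $\varphi(A)$ in $B$ has negative degree, hence degree $-1$. It thus agrees with $\varphi(A)$ outside a finite set, and therefore everywhere, because $A$ is locally free. So $F$ is torsion-free, and $v(F)=w-(u-\lambda)=2\lambda$.

By $(*)$, every proper quotient of $B$ has nonnegative degree. If $F$ were not semistable, it would therefore have a quotient $I_Z$, with $Z$ finite of length $n\geq3$. The kernel of $B\to I_Z$ would be stable by $(*)$, with Mukai vector $(a,-1,a-2+n)$. This vector has square $6-2a(n-2)<-2$, a contradiction.

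Finally, \eqref{eq:syzygy} gives $\ch_2(A)=-\ch_2(B)$, which proves~\eqref{eq:double}.
\end{proof}

\begin{lemma}\label{lem:dominant}
For general $B\in X$ we have $\dim\Hom(A,B)=1$. The rational map
\[
f\colon X\dashrightarrow Y,\qquad B\mapsto\operatorname{coker}(A\to B),
\]
is dominant of degree $2^{10}$.
\end{lemma}

\begin{proof}
Over a dense open subset of $X$ the spaces $\Hom(A,B)$ form a vector bundle. Let $g\colon T\to X$ be the associated bundle of lines over this subset. By Lemma~\ref{lem:coker}, the cokernels form a flat family $\cF$ on $S\times T$ and define a morphism $f\colon T\to Y$.

Fix a symplectic form $\sigma$ on $S$. A family $\cK$ over a smooth variety induces a holomorphic two-form $\sigma_{\cK}=\ch_2(\cK)^*\sigma$ on the base, compatibly with pullback. By Mumford's theorem~\cite{Mu}, this form depends only on the function $t\mapsto\ch_2(\cK_t)\in\mathrm{CH}_0(S)_{\mathbb{Q}}$, and it is linear in this function. The form $\sigma_X=\sigma_{\cB}$ is symplectic by fact (1). So~\eqref{eq:double} gives
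\begin{equation}\label{eq:forms}
\sigma_{\cF}=2g^*\sigma_X .
\end{equation}

Choose a smooth subvariety $Y'\subset T$ that is \'etale over a dense open subset of $\overline{f(T)}$. The class $\ch_2(\cF_t)$ depends only on $f(t)$. Hence the two pullbacks of $\sigma_{\cF}$ to $T\times_YY'$ coincide. It follows that, at a general point of $T$,
\[
\ker df\subset\ker\sigma_{\cF}=\ker dg .
\]
Since $\dim Y=\dim X$, the map $f$ is dominant and the two kernels are equal. Thus $f$ contracts the general fibre of $g$.

On the other hand, over a line in a fibre of $g$ we have $[\cF]=[B\boxtimes\cO]-[A\boxtimes\cO(-1)]$. So $f^*H$ has degree $\langle u,u-\lambda\rangle=6$ on such a line, and the line is not contracted. The fibres of $g$ are therefore points.

A quasi-universal family on the stable locus of $Y$ defines in the same way a two-form, which extends to a symplectic form $\sigma_Y$ on $\widetilde Y$. By facts (1)--(3),
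\[
\int_X(\sigma_X\bar\sigma_X)^5=\int_{\widetilde Y}(\sigma_Y\bar\sigma_Y)^5 .
\]
Equation~\eqref{eq:forms} says that $f^*\sigma_Y=2\sigma_X$. Hence $\deg f=2^{10}$.
\end{proof}

\section{Proof of the existence of the dominant maps}\label{sec:proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By Lemma~\ref{lem:dominant}, it remains to compute $f^*H$. Let $\mathcal V=R^2p_*\cB$, so that $c_1(\mathcal V)=\theta(o)$. Let $\cA$ be the kernel of $p^*\mathcal V^\vee\to\cB^\vee$. The sheaf $\cN=p_*\mathcal{H}om(\cA,\cB)$ is reflexive of rank one, hence invertible.

The tautological map $\cA\otimes p^*\cN\to\cB$ cannot vanish over a divisor $Z\subset X$, since it would then give an inclusion $\cN(Z)\subset\cN$. So outside codimension two its cokernel is a flat family of semistable sheaves inducing $f$. Hence
\[
f^*H=-\theta(u)+\theta_{\cA}(u)-6c_1(\cN).
\]
Relative duality gives $\theta_{\cB^\vee}(u)=-\theta(u^\vee)$. By~\eqref{eq:lattice},
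\[
\theta_{\cA}(u)=-2a\,\theta(o)+\theta(u^\vee)=-\theta(u).
\]
Therefore
\begin{equation}\label{eq:pullback}
f^*H=-2\theta(u)-6c_1(\cN).
\end{equation}

As in Lemma~\ref{lem:exist}, we have $p_*(\cB\otimes\cB)=0$ and $\cN=R^1p_*(\cB\otimes\cB)$. The direct summand $R^1p_*\Sym^2\cB$ is nonzero, so it equals $\cN$. By the same lemma, $R^2p_*\Sym^2\cB\to\Sym^2\mathcal V$ is surjective with torsion kernel. The first Chern class $D$ of this kernel is effective, and
\begin{equation}\label{eq:sym1}
c_1(Rp_*\Sym^2\cB)=-c_1(\cN)+(2a+1)\theta(o)+D .
\end{equation}

We now compute the left side by Grothendieck--Riemann--Roch. Since $\mathrm{H}^1(X)=0$,
\[
c_1(Rp_*(\cB\otimes\cB))=2\theta(w^\vee)=2\theta(2a\,o-u+\lambda).
\]
Let $1\otimes\gamma_0$ and $[\mathrm{pt}]\otimes\gamma_2$ be the components of $\ch(\cB)$ in $\mathrm{H}^0(S)\otimes\mathrm{H}^2(X)$ and $\mathrm{H}^4(S)\otimes\mathrm{H}^2(X)$. Then $\theta(o)=\gamma_2+2\gamma_0$ and $\theta(\lambda)=\gamma_2$. The operation $\psi^2$ multiplies these components by $2$ and $8$. Thus
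\[
c_1(Rp_*\psi^2[\cB])=8\gamma_2+4\gamma_0=2\theta(o)+6\theta(\lambda).
\]
Averaging the last two formulae gives
\begin{equation}\label{eq:sym2}
c_1(Rp_*\Sym^2\cB)=(2a+1)\theta(o)-\theta(u)+4\theta(\lambda).
\end{equation}
By~\eqref{eq:sym1} and~\eqref{eq:sym2}, $c_1(\cN)=\theta(u-4\lambda)+D$. Substituting in~\eqref{eq:pullback}, we obtain
\[
f^*H=8\,\theta(3\lambda-u)-6D=8L-6D.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:ample}
The classes $L$ and $H$ are ample on $X$ and $Y$ respectively.
\end{lemma}

\begin{proof}
For a real number $s<d/a$, put $x_s=(a,-1,s)$ and $y=(0,1,-2d/a)$. Define $\alpha>0$ by $s=d/a-ad\alpha^2$, and put $\beta=-1/a$. Then
\[
Z_s(v)\coloneqq\langle e^{(\beta+i\alpha)h},v\rangle=\tfrac1a\langle x_s,v\rangle+i\alpha\langle y,v\rangle .
\]
For a class $v$ of rank $r$ and degree $c$, the imaginary part is a positive multiple of the integer $m(v)=ac+r$.

A class of square $-2$ with $m=0$ would have the form $(ka,-k,n)$ with $k(kd-an)=-1$. This forces $a\mid d+1=a^2+4$, which is false. By~\cite[Lemma~6.2]{Br}, $Z_s$ therefore defines a stability condition $\tau_s$. Its heart is the tilt of $\operatorname{Coh}(S)$ at $c/r=\beta$. The objects of phase $1$ are built from finite length sheaves and shifts $E[1]$ of sheaves, so they admit no nonzero map to a torsion-free sheaf.

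Every $B\in X$ lies in the heart, has $m(B)=1$, and has no subobject of phase $1$. So it is $\tau_s$-stable for all $s$.

Every semistable sheaf $F$ with $v(F)=2\lambda$ lies in the heart and has $m(F)=2$. Suppose that it is not $\tau_a$-stable. Then it has exactly two stable factors, a subobject $F_1$ and a quotient $F_2$. Both have $m=1$, and the phase of $F_1$ is at least that of $F_2$. Their classes are $\lambda+\kappa$ and $\lambda-\kappa$, with $\kappa=ku+j(0,0,1)$ for some integers $k,j$. We have three constraints:
\begin{itemize}
\item $\kappa^2\geq-4$, since $(\lambda\pm\kappa)^2\geq-2$;
\item $\langle u,\kappa\rangle=6k-aj\leq0$, by the inequality of phases and $x_a=u$;
\item $k\geq0$, since $F_1$ is a sheaf of rank $1+ka$.
\end{itemize}
If $k>0$, then $\kappa^2=6k^2-2akj\leq-6$, a contradiction. So $k=0$ and $j\geq0$. Then $F_1$ is a torsion-free subsheaf of $F$ of rank one and degree zero, with $\chi(F_1)=j$. Gieseker semistability forces $j=0$. Thus $F$ is $\tau_a$-semistable, with the same Jordan--H\"older factors as for Gieseker stability.

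We apply the positivity lemma of Bayer and Macr\`i~\cite[Lemma~3.3]{BM}. Let $\cK$ be a family of $\tau_s$-semistable objects of class $v$ over a smooth projective curve, and let $z$ be the Mukai vector of its derived pushforward to $S$. The lemma says that $\operatorname{Im}(-Z_s(z)/Z_s(v))\geq0$, with equality only if the general members are S-equivalent. Let $x=x_s-ty$ be the unique vector of this form orthogonal to $v$. When $m(v)>0$, the number above is a positive multiple of
\[
\langle x,z\rangle=-\deg\theta_{\cK}(x).
\]

For $v=2\lambda$ and $s=a$, we have $x=u$. For $v=w$ and $s=a-\frac{18}{a(a-3)}$, we have
\[
u-3\lambda=\tfrac{a-3}{a}\,x_s-\tfrac3a\,y,
\]
so $x$ is a positive multiple of $u-3\lambda$. Every curve in $X$ or $Y$ is covered by a curve carrying a family. Hence $L$ and $H$ have positive degree on all curves.

They are also big, by fact (3). The varieties $X$ and $Y$ have trivial canonical class and canonical singularities. By the base point free theorem, $L$ and $H$ are semiample, and so they are ample.
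\end{proof}

Let $\mathcal M$ be the $20$-dimensional moduli space of manifolds of $K3^{[5]}$-type with a primitive polarization of square $24$ and divisibility $4$.

\begin{lemma}\label{lem:dense}
The space $\mathcal M$ is irreducible. As $a$ and $S$ vary, the pairs $(M(w),L)$ form a Zariski dense subset of $\mathcal M$.
\end{lemma}

\begin{proof}
Let $(X,L)\in\mathcal M$. By work of Markman, $\mathrm{H}^2(X,\mathbb{Z})$ has a primitive embedding in the Mukai lattice, canonical up to isometry, whose orthogonal complement is $\mathbb{Z}w$ with $w^2=8$. Let $\Lambda$ be the saturation of $\mathbb{Z}w+\mathbb{Z}L$. The isometry class of $(\Lambda,L)$ determines the connected component of $(X,L)$; see~\cite[\S2]{Ap}.

Since $L$ has divisibility $4$, the lattice $\Lambda$ is generated by $w$ and a vector $L/4+bw/8$ with $b\in\mathbb{Z}$. The square $(12+b^2)/8$ of this vector is even, so $b\equiv\pm2\pmod 8$. After changing the sign of $w$ if necessary, $\Lambda$ is generated by $w$ and $(L+w)/4$. So $\mathcal M$ is connected. Being normal, it is irreducible.

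Fix $a$. The relative moduli space over an open subset of the moduli space of K3 surfaces of degree $2d$ has a period map of rank $19$, by fact (1). So the pairs $(M(w),L)$ are dense in an irreducible divisor $\mathcal M_a\subset\mathcal M$. The transcendental lattice of a very general point of $\mathcal M_a$ is that of $S$, whose discriminant is $2a^2+6$ up to sign. The divisors $\mathcal M_a$ are therefore distinct, and their union is dense.
\end{proof}

\begin{theorem}\label{thm:main}
For every $(X,L)\in\mathcal M$ there is a dominant rational map of degree $2^{10}$ from $X$ to a projective hyperk\"ahler manifold of type $OG10$.
\end{theorem}

\begin{proof}
We first treat a general member. By Koll\'ar's effective base point freeness~\cite[Theorem~1.1 and Lemma~1.2]{Ko}, there is an integer $k$, independent of $a$ and $S$, such that $kH$ is very ample on $Y$. By Proposition~\ref{prop:main}, the composite
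\begin{equation}\label{eq:composite}
M(w)\dashrightarrow Y\hookrightarrow\mathbb{P}\bigl(\mathrm{H}^0(Y,kH)^\vee\bigr)
\end{equation}
is given by a linear subsystem of $|8kL|$. The number $N+1=h^0(8kL)$ is constant on $\mathcal M$. Adding zero coordinates, we regard~\eqref{eq:composite} as a map to $\mathbb{P}^N$.

Choose a smooth projective family $\mathcal X\to\mathcal H$, over an irreducible variety, containing every member of $\mathcal M$. After replacing $k$ by a multiple, we may assume that $8kL$ is induced by a line bundle on $\mathcal X$. Let $P\to\mathcal H$ be the vector bundle of $(N+1)$-tuples of sections of $8kL$. Let $\Sigma\subset P$ be the set of tuples that define one of the maps~\eqref{eq:composite}. By Lemma~\ref{lem:dense}, some irreducible component $P_0$ of the closure of $\Sigma$ dominates $\mathcal H$.

Replace $P_0$ by a smooth dense open subset. We may then assume that:
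\begin{itemize}
\item the closures $Y_t$ of the images of the maps $X_t\dashrightarrow\mathbb{P}^N$ form a flat family;
\item the blow-ups $\widetilde Y_t$ of their reduced singular loci form a flat family;
\item the maps $X_t\dashrightarrow Y_t$ are generically finite of constant degree.
\end{itemize}
The set $\Sigma\cap P_0$ is dense in $P_0$. At its points, the degree is $2^{10}$ and $\widetilde Y_t$ is smooth of type $OG10$. After shrinking $P_0$ again, the same holds for all $t\in P_0$. This proves the theorem on a dense open subset of $\mathcal M$.

Now let $X_0$ be an arbitrary member. Take a curve in $\mathcal H$ through $X_0$ and a general point, and pass to a finite cover. We obtain a smooth family $(X_t)$ over a disc $\Delta$, a projective family over $\Delta$ with fibres $\widetilde Y_t$ for $t\neq0$, and a family of rational maps $f_t\colon X_t\dashrightarrow\widetilde Y_t$ of degree $2^{10}$.

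For very general $t$, the map $f_t^*$ embeds the transcendental lattice of $\widetilde Y_t$ in $\mathrm{H}^2(X_t,\mathbb{Q})$. So the local monodromy is trivial on this lattice. It is finite on the N\'eron--Severi lattice, because it fixes an ample class. Thus the monodromy on $\mathrm{H}^2(\widetilde Y_t)$ is finite. By a theorem of Koll\'ar, Laza, Sacc\`a and Voisin~\cite{KLSV}, such a family becomes, after a finite base change, bimeromorphic to a smooth proper family over $\Delta$ with projective hyperk\"ahler fibres. We use this new family, whose central fibre $\widetilde Y_0$ is of type $OG10$.

Let $\Gamma_0$ be the limit in $X_0\times\widetilde Y_0$ of the graphs $\Gamma_t$ of the $f_t$. Choose relative holomorphic volume forms $\Omega_{X_t}$ and $\Omega_{\widetilde Y_t}$, and write $\Gamma_t^*\Omega_{\widetilde Y_t}=c(t)\,\Omega_{X_t}$. The equality
\begin{equation}\label{eq:volume}
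|c(t)|^2\int\Omega_{X_t}\wedge\overline{\Omega}_{X_t}=2^{10}\int\Omega_{\widetilde Y_t}\wedge\overline{\Omega}_{\widetilde Y_t}
\end{equation}
holds for small $t\neq0$, hence for $t=0$ by continuity.

The effective cycle $\Gamma_0$ has degree one over $X_0$. So exactly one of its components dominates $X_0$, and this component is the graph of a rational map $f_0$. The other components act as zero on holomorphic forms. Hence $f_0^*\Omega_{\widetilde Y_0}=c(0)\,\Omega_{X_0}$. By~\eqref{eq:volume}, $f_0$ is dominant of degree $2^{10}$.
\end{proof}

\section{Moduli of the dominated tenfolds}\label{sec:moduli}

\begin{corollary}\label{cor:moduli}
The manifolds of type $OG10$ in Theorem~\ref{thm:main} depend on $20$ moduli. Every manifold of type $OG10$ dominated by a projective manifold of $K3^{[5]}$-type has Picard number at least two. In particular, it is not a very general member of a locally complete polarized family.
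\end{corollary}

\begin{proof}
Let $f\colon X\dashrightarrow Y'$ be a dominant rational map between projective hyperk\"ahler manifolds. It induces a morphism between their rational transcendental Hodge structures, which is nonzero on two-forms. Both Hodge structures are irreducible, so this morphism is an isomorphism.

If $X$ is of $K3^{[5]}$-type, their common rank is at most $22$. If $Y'$ is of type $OG10$, its Picard number is therefore at least $24-22=2$.

In the family over $P_0$ constructed above, the same isomorphism shows that the period maps of $X_t$ and $\widetilde Y_t$ have the same generic rank. This rank is $20$, since $P_0$ dominates $\mathcal M$.
\end{proof}

Unlike the maps in~\cite{MRS} and~\cite{Fl}, ours are not quotient maps.

\begin{corollary}
For very general $(X,L)\in\mathcal M$, the extension of function fields given by Theorem~\ref{thm:main} is not Galois.
\end{corollary}

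\begin{proof}
Since $\operatorname{Pic}(X)=\mathbb{Z}L$, every birational self-map of $X$ fixes $L$ and is an automorphism. It acts by $\pm1$ on $L^\perp$, because $X$ is very general. For manifolds of $K3^{[n]}$-type, automorphisms act faithfully on $\mathrm{H}^2$~\cite{Be,HT}. So $X$ has at most two birational self-maps, whereas the extension has degree $2^{10}$.
\end{proof}

\end{document}
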